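# Semidefinite lifts of quadratic 0/1 polytopes are nearly as large as their vertex sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines, up to a lower-order term in the exponent, the size of the smallest semidefinite program describing the convex hull of the matrices $xx^T$, where $x$ ranges over a set $V$ of 0/1 vectors. Listing the vertices gives a program with a matrix variable of order $|V|$. We prove that order $|V|^{1-o(1)}$ is necessary whenever the vectors of $V$ have at most $\exp((\log_2|V|)^{1/10})$ ones. No symmetry or block structure is assumed, and the bound persists for sufficiently accurate outer approximations. In particular, the semidefinite extension complexity is $(n!)^{1-o(1)}$ for the quadratic assignment polytope and $2^{n-o(n)}$ for the cut polytope. The proof compresses a hypothetical small lift by a random linear map, and then extracts from it an impossible quantum random access code.

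**Keywords:** Semidefinite programming, Extended formulations, Positive semidefinite rank, Quadratic assignment, Cut polytope

## 1. Introduction

Many problems in combinatorial optimization ask for the minimum of a quadratic function over a set $V$ of 0/1 vectors. Examples include maximum cut, quadratic assignment, densest subgraph, and inference in pairwise graphical models. Replacing the products $x_ix_j$ by new variables turns each of them into a linear problem over the convex hull of the matrices $xx^T$. This hull is usually approached by writing it, or an enclosure of it, as a projection of the feasible set of a linear or semidefinite program [1–3]. One variable per element of $V$ always suffices. The question is how much a better choice of variables can save.

For linear programs, Yannakakis [1] reduced this question to a matrix factorization problem. Fiorini et al. [4] proved the lower bound $2^{\Omega(n)}$ for the correlation polytope, which is the case $V=\{0,1\}^n$, and Kaibel and Weltge [5] improved it to $1.5^n$. A bound of $2^{\Omega(n)}$ is also known for the quadratic assignment polytope [6], which has $n!$ vertices.

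Semidefinite programs are harder to analyze. For the cut polytope, the sum-of-squares hierarchy needs about $n/2$ levels [7], and $\lceil n/2\rceil$ levels suffice [8]. Exponential bounds for symmetric lifts are given in [9]. Without such restrictions, a counting argument shows that some 0/1 polytopes need exponential order [10]. The first explicit bound is due to Lee, Raghavendra and Steurer [11], who obtained $2^{\Omega(n^{2/13})}$ for the correlation and cut polytopes. Recent work gives $2^{\Omega(n)}$ for the perfect matching polytope [12], $\exp(\Omega(n/\log^2n))$ for approximating constraint satisfaction problems [13], and further exponential bounds based on bounded independence [14]. However, even a bound of the form $2^{\Omega(n)}$ leaves room for a large saving over the list of vertices. As far as we know, none of these works determines the base of the exponent for the cut polytope, or gives a bound close to $n!$ for quadratic assignment.

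This paper shows that no saving by a fixed power is possible. Under a mild condition on the number of ones per vector, every semidefinite lift has order $|V|^{1-o(1)}$, whatever the structure of $V$. The proof has three parts. First, a lift of order $|V|^{1-\varepsilon}$ is compressed to a factorization over a much smaller cube, in which the Fourier transform of a signed measure controls the corresponding sum of factors. Second, we construct measures on that cube whose third differences have tiny Fourier transforms, although quadratic functions can still tell the measures apart. Third, the resulting relations among the factors allow more bits to be stored in a quantum state than Nayak's bound [15] permits. The connection between semidefinite lifts and quantum communication goes back to [4].

Section 2 states the problem, and Section 3 collects background on factorizations and kernels. Section 4 contains the three parts of the proof and the main result, Theorem 3. Section 5 applies it to standard polytopes, and Section 6 discusses what remains open.

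## 2. Problem formulation

Let $\mathbb S^r_+$ be the cone of real positive semidefinite (psd) matrices of order $r$. A convex set has a *lift of order $r$* if it is a linear image of the intersection of $\mathbb S^r_+$ with an affine subspace. The least such $r$ is its *semidefinite extension complexity*, written $\operatorname{xc}_{\rm psd}$. Programs with several blocks are included by adding the orders of the blocks, and linear programs are the case of blocks of order one.

For $V\subseteq\{0,1\}^n$, define
$$\operatorname{COR}(V)=\operatorname{conv}\{xx^T:x\in V\}.$$
This polytope is a linear image of a simplex with $|V|$ vertices, so $\operatorname{xc}_{\rm psd}(\operatorname{COR}(V))\le |V|$. A *quadratic* is a real polynomial of degree at most two. On 0/1 vectors it is an affine function of $xx^T$. We write $\|f\|_\infty$ for the maximum of $|f|$ over the finite set under consideration.

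**Definition 1.** A convex set $\mathcal K\supseteq\operatorname{COR}(V)$ is a *$\delta$-accurate enclosure* if every affine function $g$ that is nonnegative on $\operatorname{COR}(V)$ satisfies $g\ge-\delta\max_{\operatorname{COR}(V)}g$ on $\mathcal K$.

The polytope itself is a $0$-accurate enclosure. Let $D$ be the largest number of ones in a vector of $V$, and put
$$N=|V|,\qquad t=\log_2N,\qquad b=\max\{D,\lceil t\rceil\}.$$
Throughout, we assume that
$$D\le\exp(t^{1/10}). \tag{1}$$
The goal is to prove that, for each fixed $\varepsilon\in(0,1)$ and all large $t$, every sufficiently accurate enclosure needs order at least $N^{1-\varepsilon}$.

All statements below are for $t$ sufficiently large in terms of $\varepsilon$, so that in particular $\ln b\le t^{1/10}$. The letter $C$ and the constants in $O(\cdot)$ depend only on $\varepsilon$. All estimates are uniform in $n$ and $V$.

## 3. Preliminaries

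### 3.1. Factorizations and two known inequalities

For matrices, $\|\cdot\|$ and $\|\cdot\|_F$ are the operator and Frobenius norms. The notation $\pm X\preceq Y$ stands for the two inequalities $X\preceq Y$ and $-X\preceq Y$.

**Property 1** [3, 4]. If $\mathcal K$ has a lift of order $r-1$, there are matrices $A(Y)\in\mathbb S^r_+$ for $Y\in\mathcal K$, and $B_g\in\mathbb S^r_+$ for each affine $g\ge0$ on $\mathcal K$, such that $g(Y)=\operatorname{tr}(A(Y)B_g)$.

This is strong duality on the smallest face of the cone containing the feasible set, with one extra diagonal entry for the constant term. The next proposition rescales the factors by the maximum-determinant argument of [16]. A related rescaling is used in [10].

**Proposition 1.** Let $0\le\delta\le1$, and suppose that a $\delta$-accurate enclosure has a lift of order $r-1$. Then there are psd matrices $A(x)$ for $x\in V$, and $B_f$ for each quadratic $f\ge0$ on $V$, of a common order at most $r$, such that
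$$\sum_xA(x)\preceq I,\qquad \operatorname{tr}A(x)\le \frac rN,\qquad \operatorname{tr}B_f\le4\|f\|_\infty, \tag{2}$$
$$N\operatorname{tr}(A(x)B_f)=f(x)+\delta\|f\|_\infty . \tag{3}$$

*Proof.* Property 1 gives psd matrices with $\operatorname{tr}(A_0(x)B_{0,f})=f(x)+\delta\|f\|_\infty\le2\|f\|_\infty$. After restricting to the range of $\sum_xA_0(x)$, this sum is positive definite. Let $X$ be a convex combination of the $A_0(x)$ with largest determinant. Differentiating $\ln\det$ in the direction $A_0(x)-X$ gives $\operatorname{tr}(X^{-1}A_0(x))\le r$. With $X'=X+N^{-1}\sum_xA_0(x)$, take
$$A(x)=N^{-1}X'^{-1/2}A_0(x)X'^{-1/2},\qquad B_f=X'^{1/2}B_{0,f}X'^{1/2}.$$
Since $X'$ is a sum of two convex combinations of the $A_0(x)$, both (2) and (3) follow. ∎

**Property 2** (Finner [17]). Let $g_1,\dots,g_M\ge0$ be functions of independent random variables, each variable occurring in at most two of the functions. Then $\mathbb E\prod_ig_i\le\prod_i(\mathbb Eg_i^2)^{1/2}$.

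**Property 3** (Nayak [15]). Suppose that each $\sigma\in\{+,-\}^d$ is encoded by a density matrix of order $r$. Suppose also that, for each position $i$, some measurement independent of $\sigma$ returns $\sigma_i$ with probability at least $2/3$. Then $\lceil\log_2r\rceil\ge(1-H_2(2/3))d\ge0.08\,d$, where $H_2$ is the binary entropy.

### 3.2. Smoothing kernels

Write $e(s)=\exp(2\pi\mathrm is)$. A summable scalar or matrix function $g$ on $\mathbb Z^K$ has Fourier transform $\hat g(\theta)=\sum_yg(y)e(\theta\cdot y)$, where $\theta\in\mathbb T^K=(\mathbb R/\mathbb Z)^K$. Let $\|\theta\|_{\mathbb T}$ be the largest distance of a coordinate of $\theta$ from an integer. For scalar $g$, define the envelope
$$g^{[\rho]}(y)=\max_{|z|_\infty\le\rho}|g(y+z)|.$$
Envelopes are subadditive in $g$, and they satisfy $(g^{[\rho]})^{[\rho']}\le g^{[\rho+\rho']}$ and $(g*g')^{[\rho]}\le g^{[\rho]}*|g'|$.

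For a positive integer $h$, let $U_h$ be the law of a sum of $b^2$ independent differences of two independent uniform elements of $\{0,\dots,h-1\}$. It is supported in $[-b^2h,b^2h]$, and
$$\hat U_h(\theta)=\Big(\frac{\sin\pi h\theta}{h\sin\pi\theta}\Big)^{2b^2}\in[0,1],\qquad \hat U_h(\theta)\le4^{-b^2}\ \text{ if }\|\theta\|_{\mathbb T}>1/h. \tag{4}$$

**Lemma 1.** For $K\le b$ and $h\ge b^7$, there are even real functions $\varphi_h,k_h$ on $\mathbb Z^K$, both with transforms in $[0,1]$, such that:

1. $\hat\varphi_h(\theta)=1$ if $\|\theta\|_{\mathbb T}\le1/h$, and $\|\varphi_h(\cdot+z)-\varphi_h\|_1\le1/8$ for $z\in\{0,1\}^K$;
2. $k_h$ is supported in $|y|_\infty\le b^2h$, and $\|k_h^{[h/b^2]}\|_1\le C$;
3. $1-\hat k_h(\theta)\le3b^3h\,4^{-b^2}$ if $\|\theta\|_{\mathbb T}\le1/h$.

*Proof.* Consider first one dimension. For $0<a\le1/2$, the Fejér kernel $\mathcal F_a(y)=a(\sin\pi ay/(\pi ay))^2$ has sum $1$ and transform $(1-\|\theta\|_{\mathbb T}/a)_+$. Its variation $\sum_y|\mathcal F_a(y+1)-\mathcal F_a(y)|$ is $O(a)$. Put
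$$\varphi=\frac{b\,\mathcal F_{b/h}-2\mathcal F_{2/h}}{b-2},\qquad k=\varphi\,\frac{U_h}{U_h(0)}.$$
Then $\hat\varphi$ takes values in $[0,1]$ and equals $1$ on $[-2/h,2/h]$. Moreover, $\|\varphi\|_1=1+O(1/b)$, and $\varphi$ has variation $O(b/h)$. Hence $\|\varphi^{[h/b^2]}\|_1=1+O(1/b)$.

Since $\hat U_h\ge0$, the function $U_h$ is largest at $0$. Therefore $|k|\le|\varphi|$ and $U_h(0)\ge1/(3b^2h)$. The transform $\hat k$ is the convolution of $\hat\varphi$ with the probability density $\hat U_h/U_h(0)$. By (4), this density has mass at most $3b^2h4^{-b^2}$ outside $[-1/h,1/h]$.

Take $K$-fold tensor products and use $K\le b$. The shift in item 1 is handled one coordinate at a time, which gives the bound $O(b^2/h)\le1/8$. ∎

## 4. The semidefinite lower bound

In Sections 4.1 and 4.2, $K\le t^{5/6}$ is a positive integer, and
$$J=\lceil4/\varepsilon\rceil,\qquad \ell=2^J-1,\qquad c=2^{-J}.$$

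### 4.1. Products of Fourier coefficients

We will group the factors $A(x)$ according to the value of $Wx$, for a random integer matrix $W$. The individual Fourier coefficients of the resulting function need not be small. However, products containing enough unrelated frequencies are small. The relevant notion is a form of dissociativity, and the computation extends the second-moment estimate used for hashing against quantum side information [18].

**Definition 2.** In a tuple $(\theta_1,\dots,\theta_\ell)\in(\mathbb T^K)^\ell$, an index $s$ is *$h$-free* if
$$\Big\|\theta_s+\sum_{q<s}a_q\theta_q\Big\|_{\mathbb T}>1/h\qquad\text{for all }a\in\{-1,0,1\}^{s-1}.$$
The set of tuples with at least $J$ such indices is denoted by $\Theta_h$.

**Lemma 2.** Let $\tilde A(x)$, $x\in V$, be psd matrices of order at most $N$ with
$$\sum_x\tilde A(x)\preceq\Gamma I,\qquad \operatorname{tr}\tilde A(x)\le\Gamma N^{-\varepsilon},\qquad \Gamma^\ell\le N^{1/4}.$$
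Let $W\in\mathbb Z^{K\times n}$ be the sum of a fixed matrix and a matrix with independent entries of law $U_h$. Put $\Delta(\theta)=\sum_xe(\theta\cdot Wx)\tilde A(x)$. Then, with probability at least $1-1/N$,
$$\int_{\Theta_h}\|\Delta(\theta_1)\cdots\Delta(\theta_\ell)\|\,d\theta\le1. \tag{5}$$

*Proof.* Choose any tuple in $\Theta_h$. Let $\Pi_s=\Delta(\theta_1)\cdots\Delta(\theta_s)$ and $m_s=\Gamma^{-2s}\,\mathbb E\|\Pi_s\|_F^2$, so that $m_0\le N$. The Cauchy–Schwarz inequality gives $\|\Delta(\theta)\|\le\Gamma$. Hence $m_s\le m_{s-1}$ for all $s$.

Now let $s$ be $h$-free, and expand
$$\|\Pi_s\|_F^2=\sum_{x_s,x_s'}e\big(\theta_s\cdot W(x_s-x_s')\big)\operatorname{tr}\big(\Pi_{s-1}\tilde A(x_s)\tilde A(x_s')\Pi_{s-1}^*\big).$$
Since $\sum_x\tilde A(x)^2\preceq\Gamma^2N^{-\varepsilon}I$, the terms with $x_s=x_s'$ sum to at most $\Gamma^2N^{-\varepsilon}\|\Pi_{s-1}\|_F^2$.

In the remaining terms, expand $\Pi_{s-1}$ and $\Pi_{s-1}^*$ as well. This gives at most $N^{2s}$ terms. Each is a nonrandom trace, of modulus at most $N\Gamma^{2s}$, multiplied by
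$$e\Big(\sum_{q\le s}\theta_q\cdot W(x_q-x_q')\Big).$$
Choose a coordinate in which $x_s$ and $x_s'$ differ. The corresponding column of $W$ occurs with frequency $\pm(\theta_s+\sum_{q<s}a_q\theta_q)$ for some $a\in\{-1,0,1\}^{s-1}$. By (4), the expectation of the phase has modulus at most $4^{-b^2}\le N^{-2t}$. Therefore $m_s\le N^{-\varepsilon}m_{s-1}+N^{-4}$.

There are at least $J$ free indices, so $m_\ell\le N^{1-\varepsilon J}+JN^{-4}\le2N^{-3}$. The integral in (5) thus has expectation at most $\sqrt2\,\Gamma^\ell N^{-3/2}\le1/N$. Markov's inequality completes the proof. ∎

The next lemma converts (5) into a matrix inequality. Call a real function $\mu$ on $\{0,1\}^K$ *admissible* if $\|\hat\mu\|_\infty\le1$. The point mass at $0$ is admissible. For a matrix function $G$ on $\mathbb Z^K$, put
$$G_\mu(y)=\sum_u\mu(u)G(y+u).$$
Define the weights
$$\kappa_h^0=\sum_{q=1}^{3^\ell}|k_h|^{*q},\qquad \kappa_h=(\kappa^0_h)^{[2K]},$$
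where $*q$ denotes a convolution power. By Lemma 1, $\kappa_h$ is supported in $|y|_\infty\le b^3h$, and
$$\|\kappa_h^{[\rho]}\|_1\le C\qquad\text{whenever }\rho+2K\le h/b^2. \tag{6}$$

**Lemma 3.** Let $b^7\le h\le N$. Let $G$ be a finitely supported psd-valued function on $\mathbb Z^K$ with $\sum_yG(y)\preceq\Gamma I$ and $\Gamma^\ell\le N^{1/4}$, and suppose that (5) holds with $\hat G$ in place of $\Delta$. Let $\Lambda\ge1$ satisfy $\|G_\mu(y)\|\le\Lambda$ for all admissible $\mu$ and all $|y|_\infty\le b^3h$. Then every admissible $\mu$ satisfies
$$\pm G_\mu(0)\preceq C_1\Lambda^{1-c/2}\Big(I+\sum_y\kappa_h(y)G(y)\Big), \tag{7}$$
where $C_1\ge1$ depends only on $\varepsilon$.

*Proof.* Fix $\mu$ and put $Z=G_\mu/\Lambda$. We construct matrices $Y_0=I,Y_1,\dots,Y_J$ such that $Y_J$ is small, and then pass from $Y_J$ back to $Y_0$.

*Construction.* Let $\ell_i=2^i-1$. We define signed measures $\pi_i$ on $(\mathbb Z^K)^{\ell_i}$, starting with the unit mass $\pi_0$ on the empty tuple. For $a\in\{-1,0,1\}^{\ell_i-1}$, let $k_{i,a}$ be the image of $k_h$ under the map $u\mapsto(a_1u,\dots,a_{\ell_i-1}u,u)$. Write $\mathbf 1_0$ for a point mass at zero, and "rev" for reversal of the coordinates. Set
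$$\pi_i=(\pi_{i-1}\otimes\pi_{i-1}^{\rm rev}\otimes\mathbf 1_0)*\mathop{\ast}_{a}\,(\mathbf 1_0-k_{i,a}),\qquad Y_i=\sum_y\pi_i(y)Z(y_1)\cdots Z(y_{\ell_i}).$$
When the convolutions are expanded, there are at most $C$ terms, each with total variation at most $C$. All the points $y_q$ that occur satisfy $|y_q|_\infty\le3^\ell b^2h\le b^3h$. Hence $\|Z(y_q)\|\le1$ and $\|Y_i\|\le C$.

*The last matrix is small.* We have $\hat Z(\theta)=\hat\mu(-\theta)\hat G(\theta)/\Lambda$, and Fourier inversion gives
$$Y_J=\int\hat\pi_J(-\theta)\,\hat Z(\theta_1)\cdots\hat Z(\theta_\ell)\,d\theta .$$
The function $\hat\pi_J$ is a product of factors in $[0,1]$. Among them are
$$1-\hat k_h\Big(\theta_{\ell_i}+\sum_{q<\ell_i}a_q\theta_q\Big)\qquad\text{for every }i\le J\text{ and every }a.$$
Outside $\Theta_h$, one of the $J$ indices $\ell_1,\dots,\ell_J$ is not free. Lemma 1 then bounds one factor by $3b^3h4^{-b^2}\le N^{-1/4}\le\Gamma^{-\ell}$. Since $\|\hat G\|\le\Gamma$, this region contributes at most $\Lambda^{-\ell}$. By (5), so does $\Theta_h$. Thus $\|Y_J\|\le2/\Lambda$.

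*Descent.* Choose any unit vector $v$, and let
$$z=Z(0)v,\qquad \xi=\sum_y\kappa_h^0(y)|Z(y)v|\le C.$$
The term of $\pi_i$ that contains no kernel $k_{i,a}$ contributes $Y_{i-1}Y_{i-1}^TZ(0)$ to $Y_i$. Consider a term containing $q\ge1$ such kernels. Each of them moves the last coordinate with coefficient $1$. The last marginal of the absolute value of this term is therefore at most $C|k_h|^{*q}$. It follows that
$$|Y_iv-Y_{i-1}Y_{i-1}^Tz|\le C\xi .$$
Taking the inner product with $z$ gives
$$|Y_{i-1}^Tz|^2\le|Y_i^Tz|+C\xi .$$
Apply this for $i=J,\dots,1$. Since $Y_0=I$ and $\xi+1/\Lambda\le C$, the $J$ square roots yield
$$|z|\le C(\xi+1/\Lambda)^{c}. \tag{8}$$

*Estimate of $\xi$.* Let $\mathcal B=\{0,\dots,K-1\}^K$ and $\mathcal B^+=\{0,\dots,K\}^K$. The values of $G_\mu$ on $w+\mathcal B$ depend only on those of $G$ on $w+\mathcal B^+$. Parseval's identity and $\|\hat\mu\|_\infty\le1$ therefore give
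$$\sum_{y\in w+\mathcal B}|G_\mu(y)v|^2\le\sum_{y\in w+\mathcal B^+}|G(y)v|^2 .$$
Multiply by $K^{-K}(\kappa_h^0)^{[K]}(w)$ and sum over $w\in\mathbb Z^K$. Since $(1+1/K)^K\le3$,
$$\sum_y\kappa_h^0(y)|G_\mu(y)v|^2\le3\sum_y\kappa_h(y)|G(y)v|^2\le3\Lambda s,\qquad s=\sum_y\kappa_h(y)\,v^TG(y)v .$$
The last inequality uses $0\preceq G(y)\preceq\Lambda I$ on the support of $\kappa_h$. By Cauchy–Schwarz, $\xi\le C(s/\Lambda)^{1/2}$. Substitution in (8) gives $|G_\mu(0)v|\le C\Lambda^{1-c/2}(1+s)$, which proves (7). ∎

### 4.2. Compression to a small cube

Inequality (7) improves the bound $\Lambda$ by a fixed power, at the price of adding a local average of $G$ to the reference matrix. The following theorem repeats this step on a sequence of scales until $\Lambda$ is a constant.

**Theorem 1.** Let $0\le\delta\le1$, and suppose that a $\delta$-accurate enclosure has a lift of order $r-1$, where $r\le N^{1-\varepsilon}$. Then there exist:

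- a number $H=\exp(O(\ln b\ln t))$;
- numbers $\omega(y)\in[1/2,1]$ and psd matrices $G(y)$, for $y\in\{0,1\}^K$;
- a positive definite matrix $S$;
- a psd matrix $B_F$ for each quadratic $F\ge0$ on $\{0,1\}^K$.

The matrices have a common order at most $r$, and
$$|\operatorname{tr}(G(y)B_F)-\omega(y)F(y)|\le\delta H\|F\|_\infty,\qquad \operatorname{tr}(SB_F)\le H\|F\|_\infty, \tag{9}$$
$$\pm\sum_y\mu(y)G(y)\preceq\|\hat\mu\|_\infty\,S\qquad\text{for every real }\mu\text{ on }\{0,1\}^K. \tag{10}$$

*Proof.* Take $A(x)$ and $B_f$ from Proposition 1, and define
$$T=\lceil2^{J+1}\ln t\rceil,\quad h_i=b^{7(T+1-i)},\quad \rho_i=b^4h_i,\quad Q=2b^3h_1,\quad \tau=(2Q+1)^{-K}.$$
Then $\ln Q=O(\ln b\ln t)$ and $\ln(1/\tau)=O(t^{14/15}\ln t)=o(t)$.

Let $W=W_1+\dots+W_T$, where the $W_i\in\mathbb Z^{K\times n}$ are independent, and $W_i$ has independent entries of law $U_{h_i}$. Each $x\in V$ has at most $b$ ones, so $|W_ix|_\infty\le b^3h_i$ and $|Wx|_\infty\le Q$. Put
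$$\mathcal G(y)=\sum_{x:\,Wx=y}A(x),\qquad p(y)=N^{-1}\,|\{x\in V:Wx=y\}|.$$
Define $w_0=0$ and $w_i=w_{i-1}^{[\rho_i]}+\kappa_{h_i}$. Since $2K+\sum_{i'>i}\rho_{i'}\le h_i/b^2$, inequality (6) gives $\|w_T\|_1\le CT$. The reference matrices are
$$S_i(y)=\tau I+\sum_uw_i(u)\,\mathcal G(y+u)=\tau I+\sum_xw_i(Wx-y)A(x).$$

*Choice of $W$.* For $1\le i\le T$ and $|y_0|_\infty\le Q+1$, write $W_{<i}=W_1+\dots+W_{i-1}$ and set
$$P_{i,y_0}=\tau I+\sum_xw_{i-1}^{[\rho_i/2]}(W_{<i}x-y_0)A(x).$$
This matrix is independent of $W_i$. Conditionally on all the other summands of $W$, Lemma 2 therefore applies to
$$\tilde A(x)=P_{i,y_0}^{-1/2}A(x)P_{i,y_0}^{-1/2},\qquad \Gamma=1/\tau,\qquad h=h_i.$$
There are $N^{o(1)}$ pairs $(i,y_0)$. Hence, with probability $1-o(1)$, inequality (5) holds for all of them.

Also, (4) gives $\mathbb E|\hat p(\theta)|^2\le2/N$ when $\|\theta\|_{\mathbb T}>1/h_T$. With probability $1-o(1)$, it follows that
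$$\int_{\|\theta\|_{\mathbb T}>1/h_T}|\hat p(\theta)|\,d\theta\le N^{-1/4}. \tag{11}$$
Fix a realization of the $W_i$ with all these properties.

*Induction over scales.* Let $\Lambda_0=1/\tau$ and $\Lambda_i=C_1\Lambda_{i-1}^{1-c/2}$. We claim that
$$\pm\mathcal G_\mu(y)\preceq\Lambda_iS_i(y)\qquad\text{for all admissible }\mu\text{ and all }y\in\mathbb Z^K. \tag{12}$$
For $i=0$, this follows from $|\mu(u)|\le\|\hat\mu\|_\infty\le1$ and $\sum_y\mathcal G(y)\preceq I$.

Assume (12) for $i-1$, and choose any $y_0$. If $|y_0|_\infty>Q+1$, then $\mathcal G_\mu(y_0)=0$ and there is nothing to prove. Otherwise, let $P=P_{i,y_0}$. We have $|Wx-W_{<i}x|_\infty\le2b^3h_i$ and $3b^3h_i\le\rho_i/2$. For $|y|_\infty\le b^3h_i$, the definition of the envelopes gives
$$S_{i-1}(y_0+y)\preceq P\preceq\tau I+\sum_xw_{i-1}^{[\rho_i]}(Wx-y_0)A(x). \tag{13}$$

Consider the function $y\mapsto P^{-1/2}\mathcal G(y_0+y)P^{-1/2}$. Its transform is $e(-\theta\cdot y_0)\Delta(\theta)$, so it satisfies (5). By the induction hypothesis and the first inequality in (13), Lemma 3 applies to it with $\Lambda=\Lambda_{i-1}$. Conjugating (7) by $P^{1/2}$ and using the second inequality in (13) gives
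$$\pm\mathcal G_\mu(y_0)\preceq\Lambda_i\Big(P+\sum_u\kappa_{h_i}(u)\,\mathcal G(y_0+u)\Big)\preceq\Lambda_iS_i(y_0).$$
This proves (12). Since $(1-c/2)^T\le1/t$ and $\ln\Lambda_0\le t$, we obtain $\Lambda_T\le3C_1^{2/c}\le C$.

*Choice of the cube.* Let $y_*$ maximize $p$, and put $p_*=p(y_*)$. Then $p_*\ge\tau=N^{-o(1)}$. By (11) and Lemma 1, $\|p-\varphi_{h_T}*p\|_\infty\le N^{-1/4}$. For $y\in\{0,1\}^K$, the shift estimate in Lemma 1 now gives
$$p(y_*+y)\ge p_*-p_*/8-2N^{-1/4}\ge p_*/2 .$$
Define
$$G(y)=\mathcal G(y_*+y)/p_*,\qquad \omega(y)=p(y_*+y)/p_*,\qquad S=\Lambda_TS_T(y_*)/p_* .$$
Then (10) follows from (12) by homogeneity in $\mu$.

*The remaining factors.* Write $F\ge0$ in multilinear form, and put
$$F^\sharp(y)=F(y)+2K\|F\|_\infty\sum_ly_l(y_l-1).$$
For $y\in\mathbb Z^K$, let $\bar y$ be the nearest point of the cube and let $d=y-\bar y$. The first partial derivatives of $F$ at $\bar y$ have modulus at most $2\|F\|_\infty$. Its quadratic coefficients have modulus at most $4\|F\|_\infty$. Hence
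$$|F(y)-F(\bar y)|\le2K\|F\|_\infty\sum_l(|d_l|+d_l^2).$$
Since $y_l(y_l-1)=|d_l|+d_l^2$, the function $F^\sharp$ is nonnegative on $\mathbb Z^K$.

Thus $f(x)=F^\sharp(Wx-y_*)$ is a nonnegative quadratic on $V$, with $\|f\|_\infty\le CK^2Q^2\|F\|_\infty$. Set $B_F=B_f$. By (2) and (3),
$$\operatorname{tr}(G(y)B_F)=\omega(y)\big(F(y)+\delta\|f\|_\infty\big),$$
$$\operatorname{tr}(SB_F)\le\frac{\Lambda_T}{p_*}\big(4\tau+2p_*\|w_T\|_1\big)\|f\|_\infty\le CT\|f\|_\infty .$$
This proves (9) with $H=CTK^2Q^2$. ∎

**Remark 1.** Compression does not increase the order of the factors, and its loss $H$ is not exponential in $K$. The second point is essential, because the measures constructed next cannot offset a loss of $2^K$.

### 4.3. An encoding with small third differences

For a graph $\mathcal H$ on $[L]=\{1,\dots,L\}$ and a set $I\subseteq[L]$, define
$$f_{\mathcal H}(I)=2-|I|+\#\{\text{nonadjacent pairs in }I\}.$$
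If $\mathcal H$ is triangle-free, Mantel's theorem gives at least $\lfloor(|I|-1)^2/4\rfloor\ge|I|-2$ nonadjacent pairs in $I$. Hence $f_{\mathcal H}\ge0$. This function vanishes on edges and on induced paths with three vertices, and it equals $1$ on nonadjacent pairs.

The next theorem encodes $I$ so that $f_{\mathcal H}(I)$ remains a quadratic function of the encoding, while linear phases depend only weakly on $I$. It uses masked additive sharing, in the spirit of leakage-resilient circuits [19]. The constants in this subsection are absolute.

**Theorem 2.** Let $L\ge3$, let $R$ be a sufficiently large integer, and put $M=\lceil50\ln R\rceil$. There are $K=O(LM^3)$, a number $\beta=O(M^3R^{-3})$, and probability measures $\nu_I$ on $\{0,1\}^K$ for $I\subseteq[L]$, with the following properties.

1. For every triangle-free graph $\mathcal H$ on $[L]$, there is a quadratic $F\ge0$ on $\{0,1\}^K$ that equals $f_{\mathcal H}(I)$ on the support of $\nu_I$ for every $I$. Moreover, $\|F\|_\infty=O(L^3M^7R^2)$.
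2. For every three-element set $I_0\subseteq[L]$,
$$\Big\|\sum_{I\subseteq I_0}(-1)^{|I|}\hat\nu_I\Big\|_\infty\le\beta .$$

*Proof.* Let $\zeta=e(1/6)$ and $\mathcal O=\mathbb Z+\mathbb Z\zeta$, and let $\mathbb U$ be the group of the six powers of $\zeta$. Note that $\zeta-1=\zeta^2\in\mathbb U$. An element of $\mathcal O$ is stored by writing its two integer coordinates in signed binary. It is then an affine function of its bits.

Choose $\lambda$ with $4MR\le2^\lambda<8MR$. Let $\mathcal D\subset\mathcal O$ consist of the elements with both coordinates in $[-2^\lambda,2^\lambda)$. Thus $|\mathcal D|\le(16MR)^2$.

*The bits.* The input bits specify:

- masks $u_i\in\mathbb U$ for $i\in[M]$, and $\gamma_{ij}=\gamma_{ji}\in\mathbb U$ for $i\ne j$, each given by a three-bit exponent of $\zeta$;
- shares $v_{a,i}\in\mathcal D$ for $a\in[L]$ and $i\in[M]$.

The remaining bits are the gate values of NAND circuits. One circuit reads only the masks, and it computes the stored forms of $u_i$ and of $\alpha_{ij}=u_i\gamma_{ij}$. For each $a$ and $i\neq j$, a separate circuit reads only $\alpha_{ij}$ and $v_{a,i}$, and it computes $z_{a,ij}=\alpha_{ij}v_{a,i}$. Put $z_{a,ii}=v_{a,i}$. Multiplication by a unit needs $O(\lambda)=O(M)$ gates, so there are $K=O(LM^3)$ bits in total.

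Call a bit string *consistent* if all its gate values are correct. On a consistent string, define $s_a=\sum_iu_iv_{a,i}\in\mathcal O$. Since $\alpha_{ij}\overline{\alpha_{ji}}=u_i\overline{u_j}$,
$$s_a\overline{s_{a'}}=\sum_{i,j}z_{a,ij}\,\overline{z_{a',ji}} . \tag{14}$$
Thus both $\operatorname{Re}s_a$ and $\operatorname{Re}(s_a\overline{s_{a'}})$ are given by quadratics in the bits.

*The measures.* Let $\mathcal P=\{p+q\zeta:p,q\in\{0,\dots,R-1\}\}$. To sample from $\nu_I$, first choose the exponents of all masks independently and uniformly in $\{0,\dots,5\}$. Next choose the $v_{a,i}$ with $i<M$ independently and uniformly in $\mathcal P$. Determine $v_{a,M}$ by requiring that $s_a=1$ for $a\in I$ and $s_a=0$ otherwise. Then $|v_{a,M}|\le2MR$, so $v_{a,M}\in\mathcal D$. Finally, evaluate all gates correctly.

*Proof of item 1.* Let $\Phi$ be the quadratic in the bits obtained by substituting (14) and the definition of $s_a$ into
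$$2-\sum_a|s_a|^2+\sum_{\{a,a'\}\text{ nonadjacent}}\operatorname{Re}(s_a\overline{s_{a'}})+2L\sum_a\big(|s_a|^2-\operatorname{Re}s_a\big). \tag{15}$$
Then $\|\Phi\|_\infty=O(L^2M^4R^2)$, and $\Phi=f_{\mathcal H}(I)$ on the support of $\nu_I$.

Choose any consistent string, and call $a$ *bad* if $s_a\notin\{0,1\}$. For bad $a$, both $|s_a|$ and $|s_a-1|$ are at least $1$. Hence $|s_a|^2-\operatorname{Re}s_a\ge|s_a|^2/2$, and the last term of (15) is at least $L\sum_{a\text{ bad}}|s_a|^2$. Replacing every bad $s_a$ by $0$ changes the other terms by at most this amount. Therefore $\Phi\ge f_{\mathcal H}(\{a:s_a=1\})\ge0$.

For a gate with inputs $x,x'$ and output $1-o$, use the penalty $xx'-2xo-2x'o+3o$ of [20]. It is $0$ if the gate is correct, and it lies in $[1,3]$ otherwise. Let $\Psi$ be the sum of these penalties. Then $F=\Phi+\|\Phi\|_\infty\Psi$ has the required properties.

*Proof of item 2.* Fix $\theta\in\mathbb T^K$, and write $\alpha_i=(\alpha_{ij})_{j\ne i}$. By the way the circuits are separated, on the sampled strings we have
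$$e(\theta\cdot y)=\psi_0(u,\gamma)\prod_{a,i}\psi_{a,i}(v_{a,i},\alpha_i),$$
where all the functions $\psi$ have modulus $1$ and do not depend on $I$. Let $\phi_a(s)$ be the expectation of $\prod_i\psi_{a,i}$, given the masks, when the shares are sampled with $s_a=s\in\{0,1\}$. Put $d_a=|\phi_a(1)-\phi_a(0)|\le2$.

Given the masks, the shares for different $a$ are independent. By Hölder's inequality,
$$\Big|\sum_{I\subseteq I_0}(-1)^{|I|}\hat\nu_I(\theta)\Big|\le\mathbb E\prod_{a\in I_0}d_a\le\max_a\mathbb E\,d_a^3 . \tag{16}$$

Fix $a$ and drop it from the notation. For a character $\chi$ of the additive group $\mathcal O$, define
$$g_i(\chi)=R^{-2}\sum_{v\in\mathcal P}\psi_i(v,\alpha_i)\chi(u_iv)\quad(i<M),\qquad g_M(\chi)=\sum_{v\in\mathcal D}\psi_M(v,\alpha_M)\chi(u_Mv).$$
Orthogonality of characters gives
$$\phi(s)=\int\overline{\chi(s)}\prod_{i=1}^Mg_i(\chi)\,d\chi,$$
where $d\chi$ is the Haar probability measure. Put $|\chi|=\max_{u\in\mathbb U}|\chi(u)-1|$. Then $d\le\int|\chi|\prod_i|g_i|\,d\chi$. Let $d'$ and $d''$ be the parts of this integral over $|\chi|\le8/R$ and $|\chi|>8/R$.

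For $i<M$ we have $|g_i|\le1$. Parseval's identity gives $\int|g_1|^2=R^{-2}$ and $\int|g_M|^2=|\mathcal D|$. Consequently,
$$d'\le128M/R. \tag{17}$$

Now let $|\chi|>8/R$. Since $\zeta^2=\zeta-1$, we have $|\chi|\le2\max\{|\chi(1)-1|,|\chi(\zeta)-1|\}$. Summing a geometric series shows that the mean of $\chi$ over $\mathcal P$ has modulus at most $4/(R|\chi|)\le1/2$. The same holds for $v\mapsto\chi(uv)$ for any unit $u$, because this character has the same value of $|\cdot|$.

The quotient of the characters $\chi(\zeta uv)$ and $\chi(uv)$ is $\chi(\zeta^2uv)$. Their Gram matrix on $\mathcal P$ therefore has norm at most $3/2$. For fixed $\alpha_i$ and $i<M$, it follows that the values of $|g_i|^2$ at $u_i=u$ and at $u_i=\zeta u$ sum to at most $3/2$. The mean of $|g_i|^2$ over $u_i$ is thus at most $3/4$.

Given all the $u_i$, each vector $\alpha_i$ is uniform, and each $\gamma_{ij}$ occurs only in $\alpha_i$ and $\alpha_j$. Apply Property 2 to the $\gamma_{ij}$. Then use the independence of the $u_i$ and Jensen's inequality. This gives
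$$\mathbb E\prod_{i<M}|g_i(\chi)|\le\prod_{i<M}\mathbb E_{u_i}\big(\mathbb E_{\alpha_i}|g_i(\chi)|^2\big)^{1/2}\le(3/4)^{(M-1)/2}.$$
Since $|\chi|\le2$ and $|g_M|\le|\mathcal D|$, we obtain $\mathbb E\,d''\le512M^2R^2(3/4)^{(M-1)/2}\le R^{-3}$.

Finally, $d\le d'+\min\{d'',2\}$ implies $d^3\le4d'^3+16d''$. Together with (16) and (17), this proves item 2. ∎

**Remark 2.** The quadratics in item 1 have size about $R^2$, whereas the third differences in item 2 have size about $R^{-3}$. The spare factor $R$ will absorb the loss $H$. Masks in $\{\pm1\}$ would not suffice, since they leave the parity of an integer $s_a$ visible to a linear phase.

### 4.4. Main result

The graphs in the following proof come from the folklore construction of many maximal triangle-free graphs, recorded in [21], with six vertices added.

**Theorem 3.** For every $\varepsilon\in(0,1)$ there is $t_0$ with the following property. Let $V\subseteq\{0,1\}^n$ satisfy (1) and $t=\log_2|V|\ge t_0$, and let
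$$0\le\delta\le b^{-3(\ln t)^2}.$$
Then every lift of a $\delta$-accurate enclosure of $\operatorname{COR}(V)$ has order at least $|V|^{1-\varepsilon}$. In particular,
$$|V|^{1-\varepsilon}\le\operatorname{xc}_{\rm psd}(\operatorname{COR}(V))\le|V| .$$

*Proof.* Suppose that some lift has order $r-1<N^{1-\varepsilon}$, so that $r\le N^{1-\varepsilon/2}$. Apply Theorem 2 with
$$m=\lceil4\sqrt t\,\rceil,\qquad L=3m+6,\qquad R=\lceil b^{(\ln t)^2}\rceil .$$
Then $M=O(t^{1/10}\ln^2t)$ and $K=O(t^{4/5}\ln^6t)\le t^{5/6}$. Hence Theorem 1 applies with $\varepsilon/2$ in place of $\varepsilon$. The quantities $L,M,H$ are all $R^{o(1)}$. For the quadratics of Theorem 2, it follows that
$$(\beta+\delta)H\|F\|_\infty\le R^{-1+o(1)}. \tag{18}$$

*The graphs.* Divide $[L]$ into six vertices called *hubs* and three classes
$$\{a_1,\dots,a_m\},\qquad\{p_1^+,\dots,p_m^+\},\qquad\{p_1^-,\dots,p_m^-\}.$$
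Assign two hubs to each class. For $\sigma\in\{+,-\}^{m\times m}$, the graph $\mathcal H_\sigma$ has the edges $p_j^+p_j^-$, the edges $a_ip_j^{\sigma_{ij}}$, and all edges from a hub to its class.

This graph is triangle-free. Indeed, the neighborhood of each hub is independent, the $a_i$ are pairwise nonadjacent, and no $a_i$ is adjacent to both ends of an edge $p_j^+p_j^-$. Write $f_\sigma=f_{\mathcal H_\sigma}$. Let $B_\sigma$ be the factor given by Theorem 1 for the quadratic that Theorem 2 associates with $\mathcal H_\sigma$.

Put $g(I)=\sum_y\nu_I(y)G(y)\succeq0$. By (9) and (18),
$$\operatorname{tr}(g(I)B_\sigma)=\omega_If_\sigma(I)+O(R^{-1+o(1)}),\qquad \omega_I\in[1/2,1]. \tag{19}$$
Let $\mathcal Z$ be the family of sets with at most three elements on which every $f_\sigma$ vanishes. Define
$$E=\beta S+\sum_{I\in\mathcal Z}g(I)\succ0 .$$
Since $|\mathcal Z|\le L^3$, relations (9), (18) and (19) give $\operatorname{tr}(EB_\sigma)=o(1)$, uniformly in $\sigma$.

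*Relations among the factors.* Write $X\approx_kY$ if $\pm(X-Y)\preceq kE$. By (10) and item 2 of Theorem 2, every triple $I_0$ satisfies
$$\pm\sum_{I\subseteq I_0}(-1)^{|I|}g(I)\preceq\beta S.$$
After deleting any terms with $I\in\mathcal Z$, the remaining sum is therefore $\approx_1 0$.

Let $o,o'$ be the hubs of a class, and let $x$ belong to that class. The sets $\{o,x\}$, $\{o',x\}$ and $\{o,o',x\}$ lie in $\mathcal Z$. Omitting braces, we obtain
$$g(x)\approx_1g(\emptyset)-g(o)-g(o')+g(oo').$$
Consequently, $g(x)\approx_2g(x')$ for any $x,x'$ in the same class.

The sets $\{p_j^+,p_j^-\}$ and $\{a_i,p_j^+,p_j^-\}$ also lie in $\mathcal Z$. Hence
$$g(a_ip_j^+)+g(a_ip_j^-)\approx_1g(a_i)+g(p_j^+)+g(p_j^-)-g(\emptyset).$$
Comparing $(i,j)$ with $(1,1)$ costs $1+6+1$ multiples of $E$. Thus, for all $i,j$,
$$g(a_ip_j^+)+g(a_ip_j^-)\preceq S',\qquad S'=g(a_1p_1^+)+g(a_1p_1^-)+8E\succ0. \tag{20}$$

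*The random access code.* The function $f_\sigma$ equals $0$ on $\{a_i,p_j^{\sigma_{ij}}\}$ and $1$ on $\{a_i,p_j^{-\sigma_{ij}}\}$. By (19),
$$1/2-o(1)\le\operatorname{tr}(S'B_\sigma)\le1+o(1).$$
Encode $\sigma$ by the density matrix $S'^{1/2}B_\sigma S'^{1/2}/\operatorname{tr}(S'B_\sigma)$. To recover $\sigma_{ij}$, use the measurement with elements
$$E^\pm=S'^{-1/2}g(a_ip_j^\pm)S'^{-1/2},\qquad I-E^+-E^- .$$
These matrices are psd by (20), and they do not depend on $\sigma$.

By (19), the outcome $-\sigma_{ij}$ has probability at least $1/2-o(1)$, and the outcome $\sigma_{ij}$ has probability $o(1)$. Return the opposite of the observed sign, or a uniformly random sign on the third outcome. The answer is correct with probability at least $3/4-o(1)\ge2/3$.

Property 3 now gives $\lceil\log_2r\rceil\ge0.08\,m^2\ge1.28\,t$. This contradicts $r\le2^t$. ∎

**Remark 3.** The lift enters the proof only through the factorization in Proposition 1. The same bound therefore holds for the dimension of any space of functions on $V$ in which every nonnegative quadratic is a sum of squares. For the full cube, this shows that the space of polynomials used in [8] has optimal dimension up to a factor $2^{o(n)}$.

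## 5. Examples

In each row of Table 1 we have $D\le t$ once $t$ is large, so (1) holds. The lower bound comes from Theorem 3, and the upper bound from the list of vertices. The $o(1)$ terms tend to zero as $|V|\to\infty$.

**Table 1.** Semidefinite extension complexity of $\operatorname{COR}(V)$.

| Set $V$ | Optimization problem | $\operatorname{xc}_{\rm psd}$ |
|---|---|---|
| $n\times n$ permutation matrices | Quadratic assignment | $(n!)^{1-o(1)}$ |
| $\{0,1\}^n$ | Binary quadratic programming | $2^{n-o(n)}$ |
| $k$-subsets of $[n]$, $1\le k\le n/2$ | Weighted densest $k$-subgraph | $\binom nk^{1-o(1)}$ |
| Indicator vectors of maps $[n]\to[q]$, $q\ge2$ | Pairwise graphical models | $q^{(1-o(1))n}$ |
| Spanning trees or Hamiltonian cycles of $K_n$ | Costs on all pairs of edges | $n^{(1-o(1))n}$ |
| Perfect matchings of $K_n$, $n$ even | Costs on all pairs of edges | $n^{(1/2-o(1))n}$ |

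### 5.1. Quadratic assignment and cuts

For quadratic assignment, $t=\Theta(n\log n)$ and $b=\lceil t\rceil$. The bound $(n!)^{1-o(1)}$ thus holds even for enclosures with relative error $\exp(-4\ln^3n)$. In particular, no formulation of order $C^n$ exists for any constant $C$.

The cut polytope on $n+1$ vertices is linearly isomorphic to $\operatorname{COR}(\{0,1\}^n)$ [22]. Its semidefinite extension complexity is therefore $2^{n-o(n)}$, and the lower bound again holds for relative error $\exp(-4\ln^3n)$.

### 5.2. Few variables with many labels

Condition (1) restricts the number of ones and not the ambient dimension. The third and fourth rows of Table 1 therefore remain valid when $k$, respectively $n$, is fixed.

For instance, take three variables with $q$ labels each. The polytope of their pairwise marginals lies in a space of dimension $O(q^2)$ and has $q^3$ vertices. Every semidefinite lift of it has order $q^{3-o(1)}$.

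## 6. Conclusions and future work

This paper proved that, for quadratic optimization over any 0/1 set satisfying (1), a semidefinite lift can improve on vertex enumeration only by a factor $|V|^{o(1)}$. This identifies the optimal exponent for the quadratic assignment polytope, the cut polytope, and the other families in Table 1.

Three questions remain open. The constants in Lemma 3 grow very quickly as $\varepsilon$ decreases, so the proof does not give a bound of the form $|V|/\operatorname{poly}(n)$. The permitted error in Theorem 3 is quasi-polynomially small in the examples, and the argument does not cover enclosures with constant relative error. Finally, we do not know whether condition (1) can be removed.
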